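\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\eps}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\starsum}[1]{\sideset{}{^*}\sum_{#1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Prime solutions of Hua's system and of norm form equations}
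\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n_1$ be large and even, let $n_2\equiv 6\md{24}$, and suppose that $n_2/n_1^2$ lies in a fixed compact subset of $(1/6,1)$. We show that there are six primes whose sum is $n_1$ and whose squares have sum $n_2$. Hua's classical theorem requires seven primes. We also give a necessary and sufficient condition for a system of equations between norm forms, of any common degree, to have a Zariski dense set of prime solutions in a given residue class.
\end{abstract}

\section{Introduction}
Let $s,n_1,n_2$ be positive integers, and consider the system
\begin{equation}\label{eq:hua}
p_1+\dots+p_s=n_1,\qquad p_1^2+\dots+p_s^2=n_2
\end{equation}
in primes $p_1,\dots,p_s$. This is the quadratic case of the Hilbert--Kamke problem in prime numbers. Hua \cite{hua} found an asymptotic formula for the number of solutions when $s\ge7$, and as far as we know solubility for all large admissible $n_1,n_2$ has remained open for every smaller $s$.

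The circle method has good reason to stop at seven. Up to logarithms, \eqref{eq:hua} should have $n_1^{s-3}$ solutions, while square root cancellation on the minor arcs only gives an error of size $n_1^{s/2}$. Thus $s=6$ lies on the convexity barrier. For the Hilbert--Kamke problem in integers of degree at least three this barrier was reached by Wooley \cite{wooley}, using translations of the variables, which do not preserve the primes. For a single quadratic equation in primes it was reached very recently.

\begin{thm}[{\cite[Theorem 1.1]{gp}}]
Every sufficiently large integer congruent to $4$ modulo $24$ is a sum of four squares of primes.
\end{thm}

Green and Peluse record that a related proof was found at the same time by Ding, Li, Liu, Sun and Zhao, and that a similar use of many small primes appears in \cite{sun}. We will use their averaging method to treat \eqref{eq:hua} with $s=6$. If all six primes exceed $3$, then necessarily $n_1$ is even, $n_2\equiv6\md{24}$ and $n_1^2/6\le n_2<n_1^2$. Away from the two endpoints these conditions are sufficient.

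\begin{thm}\label{thm:main}
Let $\eps>0$. Let $n_1$ be even and sufficiently large in terms of $\eps$, let $n_2\equiv6\md{24}$, and suppose that
\[(\tfrac16+\eps)n_1^2\le n_2\le(1-\eps)n_1^2.\]
Then \eqref{eq:hua} is soluble in primes with $s=6$. The number of solutions is at least $n_1^{3-o(1)}$.
\end{thm}

In fact one may impose a further linear equation.

\begin{thm}\label{thm:triples}
Let $\eps>0$. Let $c_1,c_2$ be odd positive integers with $(c_1,c_2,15)=1$ and $\eps\le c_1/c_2\le1/\eps$. Let $n_2\equiv6\md{24}$ be sufficiently large in terms of $\eps$, with
\[(\tfrac13+\eps)(c_1^2+c_2^2)\le n_2\le(1-\eps)(c_1^2+c_2^2).\]
Then the system
\begin{equation}\label{eq:triples}
p_1+p_2+p_3=c_1,\qquad p_4+p_5+p_6=c_2,\qquad p_1^2+\dots+p_6^2=n_2
\end{equation}
has at least $n_2^{1-o(1)}$ solutions in primes.
\end{thm}

Our second problem lies on the same barrier, but in arbitrary degree. Let $n,r\ge2$. For $1\le j\le r$ let $K_j$ be a number field of degree $n$ with $\Q$-basis $\omega_{j,1},\dots,\omega_{j,n}$, let $a_j\in\Q^\times$, and put
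$F_j(\vx_j)=a_jN_{K_j/\Q}(x_{j,1}\omega_{j,1}+\dots+x_{j,n}\omega_{j,n})$. Let $V\subset\mathbb{A}^{rn}$ be the variety
\begin{equation}\label{eq:norm}
F_1(\vx_1)=\dots=F_r(\vx_r).
\end{equation}
Following Bourgain, Gamburd and Sarnak \cite{bgs}, one asks when the points with prime coordinates are Zariski dense. For $r=2$ we have a form of degree $n$ in $2n$ variables. The general theorems on prime zeros of forms \cite{cm,lz,yam} need the number of variables to be at least exponential in the degree, and the families of Horesh and Nevo \cite{hn} are treated by solving linear equations in primes.

The answer cannot be purely local. As an example, take
\begin{equation}\label{eq:example}
x_1^2+72x_2^2=x_3^2+144x_4^2,\qquad x_1\equiv1\md 8.
\end{equation}
We check in Section \ref{sec:ex} that this has solutions in positive reals and in units of every $\Z_p$. Suppose that the $x_i$ are odd primes. Then $x_1+12x_4$ is prime to $3$ and congruent to $5$ modulo $8$, so it has a prime factor $\ell\ne3$ with $\big(\frac2\ell\big)=-1$. Since $\ell$ divides $x_1^2-144x_4^2=x_3^2-72x_2^2$, we get $x_2=x_3=\ell$. This is the kind of obstruction to primitive zeros of quaternary forms found by Lindqvist \cite{lin}. We show that an obstruction to primitive integer solutions is the only thing that can go wrong.

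\begin{thm}\label{thm:norm}
There is a positive integer $M$, depending only on $F_1,\dots,F_r$, with the following property. Let $D$ be a positive multiple of $M$ and let $\vb\in\Z^{rn}$ have all its entries prime to $D$. Then the prime solutions of \eqref{eq:norm} with $\vx\equiv\vb\md D$ are Zariski dense in $V$ if and only if \eqref{eq:norm} has one solution in positive integers with $\vx\equiv\vb\md D$ and with each $\vx_j$ primitive.
\end{thm}

\begin{cor}\label{cor}
If $F_1(1,\dots,1)=\dots=F_r(1,\dots,1)$, then the prime solutions of \eqref{eq:norm} are Zariski dense in $V$.
\end{cor}

The averaging idea is that of \cite{gp}. One multiplies a solution by many Gaussian integers of the same norm, and after Cauchy--Schwarz one is left with linear patterns in the primes. We use it for the Eisenstein integers, which act on triples with a given sum and sum of squares, and for general number fields. In the latter case the circle method is not available for the main term, and we use a parametrisation by relative norms instead. As in \cite{gp}, the solutions we find are atypical, so we obtain no asymptotic formula. We are also unable to treat \eqref{eq:hua} with $s=5$.

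\subsection*{Notation}
Throughout, $X$ is large, $L=\log X$ and $Q=\exp(L^{1/10})$. An integer is \emph{rough} if it has no prime factor less than $Q$. We put $\vartheta(x)=\log x$ if $x$ is prime and $\vartheta(x)=0$ otherwise, and functions on $\Z$ are extended by zero to $\Q$. We write $\tau$ for the divisor function, $e_q(x)=e(x/q)=e^{2\pi ix/q}$, and $\sum^*$ for a sum over reduced residues. The normalised Gowers norm on $[1,X]$ is $\|\cdot\|_{U^s[X]}$, as in \cite[Definition 1.1]{tt}. Implied constants may depend on $\eps$ in Theorems \ref{thm:main} and \ref{thm:triples}, and on all data other than $X$ in Theorem \ref{thm:norm}.

\subsection*{Outline}
Section \ref{sec:av} contains the averaging argument in the generality we need. In Section \ref{sec:quad} we count points on a quaternary quadric in residue classes and estimate the local densities. The theorems are proved in Section \ref{sec:proof}, and Section \ref{sec:ex} contains two examples.

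\section{The Green--Peluse averaging method}\label{sec:av}
Let $\Lambda_Q$ be $\prod_{p<Q}(1-1/p)^{-1}$ times the indicator function of the rough numbers. For a small absolute constant $c_0$ there is at most one primitive real character $\chi$, of conductor $q_0<Q$, whose $L$-function has a real zero $\beta>1-c_0/\log Q$. Put $\widetilde\Lambda(x)=\Lambda_Q(x)(1-\chi(x)x^{\beta-1})$ if $\chi$ exists, and $\widetilde\Lambda=\Lambda_Q$ otherwise.

\begin{thm}\label{thm:unif}
For each $s\ge2$ there is a constant $0<c\le1/10$ such that
\[\|\Lambda-\widetilde\Lambda\|_{U^s[X]}\ll\exp(-L^c),\qquad\|\widetilde\Lambda-\Lambda_Q\|_{U^s[X]}\ll q_0^{-c}.\]
\end{thm}
The first bound is due to Leng \cite{leng} and rests on the inverse theorem of \cite{lss}; see \cite[Proposition 4.6]{mtw}. The second is \cite[Theorem 2.5]{tt}. The next lemma lets us ignore $\chi$ from now on.

\begin{lem}\label{lem:model}
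Fix $s\ge2$. For large $X$ there are a number $B$ with $\log L\le B\le L^{1/10}$ and a function $\nu$ with $0\le\nu\ll L$, such that $\nu(x)\ge e^{-B}$ for all rough $x\in[2,X]$ and
\[\|\vartheta-\nu\|_{U^s[X]}\le\exp(-B^3).\]
\end{lem}
\begin{proof}
Proper prime powers contribute a negative power of $X$ to the norm, so Theorem \ref{thm:unif} holds with $\vartheta$ in place of $\Lambda$. If $\chi$ exists and $q_0\le\exp(L^{c/4})$, take $\nu=\widetilde\Lambda$ and $B=2L^{c/4}$. The classical bound $1-\beta\gg q_0^{-1/2}(\log q_0)^{-2}$ gives $\nu(x)\ge1-2^{\beta-1}\ge e^{-B}$ for rough $x\ge2$. In all other cases take $\nu=\Lambda_Q$ and $B=\log L$.
\end{proof}

Call a quantity \emph{moderate} if it is at most $\exp(O(B^2))$. Moderate quantities are $X^{o(1)}$, and also $\exp(o(B^3))$. A product of $O(B)$ numbers of size $L^{O(1)}$ is moderate. We need the generalised von Neumann inequality with polynomial dependence on the coefficients.

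\begin{lem}\label{lem:gvn}
Fix $n\ge2$ and $t\ge\max(n,3)$. Let $\psi_1,\dots,\psi_t:\Z^n\to\Z$ be affine maps whose linear parts have coefficients at most $H\ge2$, are pairwise non-proportional, and have rank $n$. If $f_i:\Z\to[-1,1]$ are supported in $[1,X]$, then
\[\sum_{\alpha\in\Z^n}\prod_{i=1}^tf_i(\psi_i(\alpha))\ll H^{O(1)}X^n\min_i\|f_i\|_{U^{t-1}[X]}.\]
\end{lem}
\begin{proof}
We may assume that the first $n$ linear parts have determinant $\pm\Delta$ with $\Delta>0$ and, after a translation, that every $\psi_i(0)$ lies in $[1,X]$. If $\psi_i(\alpha)\in[1,X]$ for $i\le n$, then $\psi_i(\alpha)\ll H^nX$ for all $i$. Take a prime $\ell$ of size $CH^nX$, with $C$ a large constant.

The image of $(\psi_1,\dots,\psi_n)$ is a union of at most $\Delta^n$ classes modulo $\Delta$. Fix one, and restrict $f_1,\dots,f_n$ to the corresponding classes. This does not increase their Gowers norms, since the restriction is an average of twists by linear phases. The sum is now unchanged if we regard the $f_i$ as functions on $\F_\ell$ and let $\alpha$ run over $\F_\ell^n$. Indeed, in both sums the first $n$ factors are supported on points which correspond bijectively to the points of $[1,X]^n$ in the chosen class, and the other factors agree there.

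The linear parts are pairwise non-proportional modulo $\ell$. Fix $i$, and for $j\ne i$ choose $v_j\in\F_\ell^n$ on which the linear parts of $\psi_j$ and $\psi_i$ take the values $0$ and $1$. Replace $\alpha$ by $\alpha+\sum_{j\ne i}y_jv_j$ and average over the $y_j$. Then $t-1$ applications of Cauchy--Schwarz bound the sum by $\ell^n\|f_i\|_{U^{t-1}(\F_\ell)}\ll\ell^n\|f_i\|_{U^{t-1}[X]}$.
\end{proof}

The following is a general form of \cite[Proposition 1.2]{gp}.

\begin{prop}\label{prop:var}
Fix $t\ge n\ge2$, and take $\nu,B$ from Lemma \ref{lem:model} with $s=2t-1$. For each $\pi$ in a finite set $\Pi$, let $\psi_{\pi,1},\dots,\psi_{\pi,t}:\Z^n\to\Q$ be affine maps whose linear parts have rank $n$ and coefficients of moderate height. Suppose that all $t|\Pi|$ linear parts are pairwise non-proportional. Given intervals $I_1,\dots,I_t\subset[1,X]$, put
\[A_f(\alpha)=\frac1{|\Pi|}\sum_{\pi\in\Pi}\prod_{i=1}^t(f1_{I_i})(\psi_{\pi,i}(\alpha)).\]
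Let $\cW\subset\Z^n$ be a union of classes to a moderate modulus. Suppose that, for each $\pi$, at most $Z$ points $\alpha\in\cW$ satisfy $\psi_{\pi,i}(\alpha)\in I_i$ for all $i$. Then
\[\sum_{\alpha\in\cW}|A_\vartheta(\alpha)-A_\nu(\alpha)|^2\ll L^{2t}Z|\Pi|^{-1}+X^n\exp(-B^3/2).\]
\end{prop}
\begin{proof}
Expand the square as an average over $\pi,\pi'\in\Pi$. The terms with $\pi=\pi'$ give the first term of the bound. For $\pi\ne\pi'$, telescoping leaves $O(1)$ sums of products of $2t$ functions of size $O(L)$, one of which is $(\vartheta-\nu)1_{I_i}$. Fourier expansion of $1_{I_i}$ shows that this function has $U^{2t-1}[X]$ norm $O(L\exp(-B^3))$. Split $\cW$ into classes to a moderate modulus which clears the denominators of the $2t$ linear parts. On each class, each map is either always or never integral. Now apply Lemma \ref{lem:gvn} to each class, with $H$ moderate.
\end{proof}

Main terms will come from the following sieve bound.

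\begin{lem}\label{lem:sieve}
Fix $C>1$ and $\delta>0$. Let $(a_\xi)$ be a finite family of non-negative numbers, and for each $p$ in some set of primes less than $Q$ let $E_p$ be a set of indices. Suppose that for every squarefree product $l$ of these primes
\[\sum_{\xi\in\bigcap_{p\mid l}E_p}a_\xi=Y\big(g(l)+O(l^CX^{-\delta})\big),\]
where $g$ is multiplicative and $0\le g(p)\le\min(C/p,1-1/C)$. Then the sum of $a_\xi$ over the indices lying in no $E_p$ is $\gg YL^{-O(1)}$.
\end{lem}
\begin{proof}
Apply the fundamental lemma \cite[Lemma 6.3]{ik} with level $X^{\delta/(2C+2)}$. The sum is at least $(1-o(1))Y\prod_p(1-g(p))-O(YX^{-\delta/2})$, and the product is $\gg(\log Q)^{-C}$.
\end{proof}

\section{The quadric $N(z_1)+N(z_2)=m$}\label{sec:quad}
Let $\zeta=e(1/3)$ and $\cO=\Z[\zeta]$, with norm $N$ and trace $\Tr$. To a triple $(x_0,x_1,x_2)$ with sum $c$ we attach $z=x_0+\zeta x_1+\zeta^2x_2$. Then
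\[x_i=\tfrac13\big(c+\Tr(\zeta^{-i}z)\big),\qquad x_0^2+x_1^2+x_2^2=\tfrac13\big(c^2+2N(z)\big).\]
For $z=(z_1,z_2)\in\cO^2\cong\Z^4$, call the six numbers $\frac13(c_j+\Tr(\zeta^{-i}z_j))$ the \emph{entries} of $z$. Solving \eqref{eq:triples} amounts to finding $z$ with prime entries and
\[F(z):=N(z_1)+N(z_2)=m,\qquad\text{where }m=\tfrac12(3n_2-c_1^2-c_2^2).\]
If $\cA\subset\Z_p^4$ is a union of classes modulo a power of $p$, put
\[\sigma_p(\cA)=\lim_{j\to\infty}p^j\operatorname{meas}\{z\in\cA:F(z)\equiv m\md{p^j}\},\qquad\sigma_p=\sigma_p(\Z_p^4).\]
For a weight $W$ on $\R^4$ put $\sigma_\infty(W)=\lim_{\delta\to0}(2\delta)^{-1}\int_{|F(x)-1|\le\delta}W(x)\,dx$.

\subsection*{Counting in a residue class}
We use the $\delta$-method of \cite{dfi,hb}, treating the congruence condition as in \cite[Section 3]{lin}. The argument is standard, but we need to keep track of the modulus.

\begin{lem}\label{lem:count}
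Let $W$ be smooth with compact support, let $m,h\ge1$, $b\in\Z^4$ and $P=\sqrt m$. Then, with $\eta=1/100$,
\[\sum_{\substack{z\equiv b\md h\\F(z)=m}}W(z/P)=\sigma_\infty(W)\,m\prod_p\sigma_p(b+h\Z_p^4)+O(h^{O(1)}P^{2-\eta}).\]
The implied constant depends only on bounds for the support and derivatives of $W$.
\end{lem}
\begin{proof}
Let $R=P^{1-\eta}$. By \cite[Proposition 1.2]{mv}, for every integer $u$ and every $A>0$,
\[1_{u=0}=\sum_{q\le R}\ \starsum{a\md q}\int_{|\beta|<(qR)^{\eta-1}}\kappa_q(\beta)e((a/q+\beta)u)\,d\beta+O_A(R^{-A}),\]
where $\kappa_q(\beta)\ll1$, and $\kappa_q(\beta)=1+O_A((q/R)^A)$ for $|\beta|\le R^{-2}$. By Poisson summation our sum is, up to a negligible error,
\begin{equation}\label{eq:delta}
\sum_{q\le R}\Big(\frac P{hq}\Big)^4\sum_{\vc\in\Z^4}e_{hq}(\vc\cdot b)S_q(\vc)\int_{|\beta|<(qR)^{\eta-1}}\kappa_q(\beta)I\Big(\beta P^2,\frac{P\vc}{hq}\Big)d\beta,
\end{equation}
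where
\begin{align*}
S_q(\vc)&=\starsum{a\md q}\ \sum_{y\md q}e_q\big(a(F(b+hy)-m)+\vc\cdot y\big),\\
I(\gamma,v)&=\int W(x)e\big(\gamma(F(x)-1)-v\cdot x\big)\,dx.
\end{align*}

Write $q=q_1q_2$ with $(q_1,6h)=1$ and $q_2\mid(6h)^\infty$. Then $S_q(\vc)=S_{q_1}(\bar q_2\vc)S_{q_2}(\bar q_1\vc)$. In the first factor we substitute $z=b+hy$ and complete the square. As $F$ has square determinant, this gives $q_1^2$ times a root of unity times a Kloosterman sum with one argument $-m$. By Weil's bound the first factor is $O(q_1^{5/2+\eps}(q_1,m)^{1/2})$. In the second factor, squaring out the sum over $y$ gives the bound $O(h^4q_2^3)$. Since $\sum_{q_2}q_2^{-1/2}\ll h$, we get
\begin{equation}\label{eq:Sq}
\sum_{q\le Z}\max_{\vc}|S_q(\vc)|\ll h^{O(1)}m^\eps Z^{7/2+\eps}.
\end{equation}

Fourier inversion of $W$ and the Fresnel integral give $I(\gamma,v)\ll(1+|\gamma|)^{-2}$ uniformly in $v$. Integration by parts gives $I(\gamma,v)\ll_A|v|^{-A}$ when $|v|\ge P^\eta(1+|\gamma|)$, so such terms are negligible. The remaining terms with $\vc\ne0$ have $|\vc|\ll hP^{4\eta}$ and $1+|\gamma|\gg P^{1-\eta}/(hq)$. For each of them the integral over $\beta$ is $O(hqP^{\eta-3})$. By \eqref{eq:Sq} they contribute
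\[\ll hP^{1+17\eta}\sum_{q\le P}q^{-3}\max_{\vc}|S_q(\vc)|\ll h^{O(1)}P^{3/2+18\eta}.\]

For $\vc=0$ the integral in \eqref{eq:delta} is always $O(P^{-2})$. If $q\le P^{1/2}$ it equals $P^{-2}(\sigma_\infty(W)+O(P^{-2\eta}))$, because $\int I(\gamma,0)\,d\gamma=\sigma_\infty(W)$. By \eqref{eq:Sq} we may discard the terms with $q>P^{1/2}$ and then complete the series. Finally $h^{-4}\sum_qq^{-4}S_q(0)=\prod_p\sigma_p(b+h\Z_p^4)$, by multiplicativity and orthogonality.
\end{proof}

\subsection*{The local densities}
Let $\cG_p\subset\Z_p^4$ be the set of $z$ whose six entries lie in $\Z_p^\times$. It is a union of classes modulo $p$ if $p\ne3$, and modulo $9$ if $p=3$.

\begin{lem}\label{lem:local}
Under the hypotheses of Theorem \ref{thm:triples} the following hold.
\begin{itemize}
\item[(i)] $\sigma_p(\cG_p)\gg1$, uniformly in $p$.
\item[(ii)] If $p\ge5$, then $1-p^{-2}\le\sigma_p\le1+p^{-1}$ and $\sigma_p(\cG_p)\ge(1-17/p)\sigma_p$.
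\item[(iii)] Let $p\equiv1\md3$, $p\ge13$ and $p\nmid m$. Let $\cA$ be the set on which a given $z_j$ is divisible by a given prime of $\cO$ above $p$. Then $\sigma_p(\cA)=(p-1)/p^2$ and $\sigma_p(\cA\cap\cG_p)\ge(1-10/p)\sigma_p(\cA)$.
\end{itemize}
\end{lem}
\begin{proof}
By Hensel's lemma, a class modulo $p^j$ on which $F\equiv m$ and $p\nmid\nabla F$ has density $p^{-3j}$. For $p\ne3$ the condition on $\nabla F$ just says that $z\not\equiv0\md p$.

For $p\ge5$ and $h=1$, the sum $S_{p^j}(0)$ is $p^{2j}$ times a Ramanujan sum. Hence $\sigma_p=(1-p^{-2})\sum_{p^j\mid m}p^{-j}$, which gives the first part of (ii). If $u\ne0$, the smooth conic $N(z_j)=u$ has at least $p-1$ points over $\F_p$. Each entry vanishes on a line, so at least $p-7$ of these points have three nonzero entries. There are at least $p-2$ ways to write $m$ as a sum of two nonzero residues, so
\[\sigma_p(\cG_p)\ge(1-2/p)(1-7/p)^2\qquad(p\ge11).\]
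This completes (ii), which is trivial for smaller $p$, and proves (i) for $p\ge11$.

In (iii), $z_j$ lies on a line modulo $p$ on which $N$ vanishes, and the other variable lies on the conic $N=m$, which has $p-1$ points. None of the forms $\Tr(\zeta^{-i}z_j)$ vanishes identically on the line. So at least $(p-3)(p-7)$ of the $p(p-1)$ classes lie in $\cG_p$.

It remains to prove (i) for $p\le7$. Let $p=2$. Then $4\mid m$ and $2\Z_2^4\subset\cG_2$. Putting $z=2y$, and noting that $F$ takes both values on the nonzero classes modulo $2$, we get $\sigma_2(\cG_2)\ge\frac14\cdot\frac18$.

Let $p=3$. Choose integer triples with sums $c_1,c_2$ and with entries prime to $3$. Their sum of squares is congruent to $n_2$ modulo $3$, so the corresponding $z$ has $F(z)\equiv m\md9$. As $3\nmid(c_1,c_2)$ we have $3\nmid m$, so $3\nmid\nabla F(z)$ by Euler's identity. Thus $\sigma_3(\cG_3)\ge9^{-3}$.

For $p=5,7$ we need two triples in $\F_p^\times$, not both constant, with sums $c_1,c_2$ and total sum of squares $n_2$. By scaling, it is enough to list triples with sum $0$ or $1$. Modulo $7$, the triples $(1,2,4)$ and $(y,y,-2y)$ have sum $0$ and sums of squares $0,3,5,6$. The triples $(1,1,6)$, $(1,2,5)$, $(1,3,4)$, $(2,3,3)$ have sum $1$ and sums of squares $3,2,5,1$. Since $4+4>7$, every $n_2$ is attained.

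Modulo $5$, the triples $(y,y,-2y)$ have sums of squares $\pm1$. The triples $(1,1,4)$, $(1,2,3)$, $(3,4,4)$, $(2,2,2)$ have sum $1$ and sums of squares $3,4,1,2$. One of $c_1,c_2$ is nonzero and so gives four values. The other gives at least two values from non-constant triples, and $4+2>5$.
\end{proof}

\section{Proof of main results}\label{sec:proof}
In the proofs of Theorems \ref{thm:triples} and \ref{thm:norm} we put $k=\lceil C_0B\rceil$, where $C_0$ is a large constant chosen last. The constants in expressions $e^{-O(B)}$ and $L^{O(1)}$ do not depend on $C_0$.

\begin{proof}[Proof of Theorem \ref{thm:triples}]
Put $X=c_1+c_2$, so that $m\asymp X^2$, and take $\nu,B$ from Lemma \ref{lem:model} with $s=5$. Since $m$ has $O(L)$ prime factors, we can choose $2k$ distinct primes $p\equiv1\md3$ in $[13,L^2]$ which do not divide $m$. Let $d_1$ be the product of $k$ of them and $d_2$ the product of the others. Both are moderate.

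Factor each of these primes as $\varpi_p\bar\varpi_p$ in $\cO$. Let $\Pi_j$ consist of the $2^k$ products obtained by choosing one of $\varpi_p,\bar\varpi_p$ for each $p\mid d_j$. Every element of $\Pi_j$ has norm $d_j$. For $\alpha\in\cO$ put
\[A_{j,f}(\alpha)=2^{-k}\sum_{\pi\in\Pi_j}\prod_{i=0}^2(f1_{[2,X]})\Big(\frac{c_j+\Tr(\zeta^{-i}\pi\alpha)}3\Big),\]
and let
\[T(f)=\sum_{d_1N(\alpha_1)+d_2N(\alpha_2)=m}A_{1,f}(\alpha_1)A_{2,f}(\alpha_2).\]
For fixed $\pi_1,\pi_2$, the nonzero terms of $T(\vartheta)$ give distinct prime solutions of \eqref{eq:triples}, namely the entries of $(\pi_1\alpha_1,\pi_2\alpha_2)$. So it suffices to prove that $T(\vartheta)\ge X^{2-o(1)}$.

We first bound $T(\nu)$ from below. Choose $y\in(0,1/3)$ with $(1-2y)^2+2y^2=n_2/(c_1^2+c_2^2)$. Then $y\ge\eps/4$, and the triples $c_j(1-2y,y,y)$ give a real point $z^*$ of $F=m$. Let $W$ be the translate to $z^*/P$ of a fixed bump function with values in $[0,1]$. If its radius is small in terms of $\eps$, then all entries of $z$ lie in $[2,X]$ whenever $W(z/P)\ne0$. Also $\sigma_\infty(W)\gg1$.

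Fix $\pi_j\in\Pi_j$. Give the weight $W(z/P)$ to each $z\in\pi_1\cO\times\pi_2\cO$ which satisfies $F(z)=m$ and lies in $\cG_2$ and $\cG_3$. For $5\le p<Q$ let $E_p$ be the set of $z\notin\cG_p$. For $p\mid d_1d_2$ let $\cA_p$ be the set in Lemma \ref{lem:local}(iii) determined by $\pi_1,\pi_2$, and otherwise let $\cA_p=\Z_p^4$. Sum Lemma \ref{lem:count} over the relevant classes modulo $h=\operatorname{lcm}(18,d_1d_2,l)$. Together with Lemma \ref{lem:local}, this verifies the hypothesis of Lemma \ref{lem:sieve} with $g(p)=1-\sigma_p(\cA_p\cap\cG_p)/\sigma_p(\cA_p)$ and
\[Y=\sigma_\infty(W)\,m\,\sigma_2(\cG_2)\sigma_3(\cG_3)\prod_{p\ge5}\sigma_p(\cA_p)\gg\frac{X^2}{d_1d_2L}.\]
The points which survive the sieve have rough integer entries in $[2,X]$. Averaging over $\pi_1,\pi_2$ gives
\begin{equation}\label{eq:Tmain}
T(\nu)\ge e^{-O(B)}\frac{X^2}{d_1d_2}.
\end{equation}

We now replace $\nu$ by $\vartheta$. The linear forms $\alpha\mapsto\Tr(\zeta^{-i}\pi\alpha)$, for $\pi\in\Pi_1$ and $0\le i\le2$, are pairwise non-proportional. This amounts to saying that $\zeta^i\pi/\pi'$ is irrational unless $i=0$ and $\pi=\pi'$. It is clear if $\pi=\pi'$, and otherwise the quotient has valuations $1$ and $-1$ at two conjugate primes.

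Every $\alpha_1$ occurring in $T(f)$ lies in $\cW=\{\alpha:d_1N(\alpha)\equiv m\md{d_2}\}$, which is a union of $\phi(d_2)$ classes modulo $d_2$. Each class contains $O(X^2/(d_1d_2^2))$ points with $|\alpha|\ll X/\sqrt{d_1}$. So Proposition \ref{prop:var} applies with $Z\ll X^2/(d_1d_2)$. Writing $\Delta_j=A_{j,\vartheta}-A_{j,\nu}$, we get
\[\sum_{\alpha\in\cW}|\Delta_1(\alpha)|^2\ll2^{-k}L^6\frac{X^2}{d_1d_2}.\]
There are at most $6\tau(u)$ elements of $\cO$ of norm $u\ge1$. If $d_1u_1+d_2u_2=m$, then $u_1$ lies in a fixed reduced class modulo $d_2$ and $u_2$ lies in a fixed reduced class modulo $d_1$. In particular neither is zero. Shiu's bound \cite{shiu} gives $\sum_{u\le U,\,u\equiv a\,(d)}\tau(u)^3\ll Ud^{-1}(\log U)^{O(1)}$ for $(a,d)=1$ and $d\le U^{1/2}$. By Cauchy--Schwarz,
\begin{align*}
\sum_{d_1N(\alpha_1)+d_2N(\alpha_2)=m}|\Delta_1(\alpha_1)|&\ll\Big(\sum_{\alpha\in\cW}|\Delta_1(\alpha)|^2\Big)^{1/2}\Big(\sum_{d_1u_1+d_2u_2=m}\big(\tau(u_1)^3+\tau(u_2)^3\big)\Big)^{1/2}\\
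&\ll2^{-k/2}L^{O(1)}\frac{X^2}{d_1d_2}.
\end{align*}
The same holds for $\Delta_2(\alpha_2)$. Since $A_{j,\vartheta},A_{j,\nu}\ll L^3$, it follows that
\[T(\vartheta)-T(\nu)\ll2^{-k/2}L^{O(1)}\frac{X^2}{d_1d_2}.\]
As $L\le e^B$, this is less than half the right side of \eqref{eq:Tmain} once $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\eps<1/3$. Put $\rho=n_2/n_1^2$ and $\rho'=\max(1/2,\rho+\eps/2)$. Then $1/3+\eps\le\rho/\rho'\le1-\eps/2$. Choose $y\ge1/2$ with $y^2+(1-y)^2=\rho'$, so that $1-y\ge(1-\rho')/2\ge\eps/4$. Take any $c_1\equiv1\md{30}$ with $c_1/n_1$ sufficiently close to $y$ in terms of $\eps$, and put $c_2=n_1-c_1$. Theorem \ref{thm:triples} applies with $\eps/8$ in place of $\eps$, and there are $\gg n_1$ choices of $c_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Over $\mathbb{C}$ each $F_j$ is a product of $n$ independent linear forms. Hence the part of $V$ where $F_1\ne0$ is smooth and isomorphic to a torus. Its complement in $V$ has codimension $r$ in $\mathbb{A}^{rn}$, whereas every component of $V$ has codimension at most $r-1$. So $V$ is irreducible. A Zariski dense set of prime solutions therefore contains one with $x_{j,1}\ne x_{j,2}$ for every $j$, which proves necessity.

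\emph{Step 1: set-up.} Let $\cO_j$ be the ring of integers of $K_j$, and let $\omega_{j,i}^*$ be the dual basis under the trace. We call the numbers $\Tr(\omega^*_{j,i}\alpha)$ the coordinates of $\alpha$. Choose $M$ so that every prime $p\nmid M$ has the following properties: $p>2rn^r$, $p$ is unramified in each $K_j$, the $\omega_{j,i}$ form a basis of $\cO_j\otimes\Z_p$, and each $\omega^*_{j,i}$ is a unit in that ring.

Let $u=(u_j)$, with $u_j\in K_j$, correspond to the given solution. There is a power $D_1$ of $D$ such that, whenever $\alpha\equiv1\md{D_1\cO_j}$, the coordinates of $u_j\alpha$ are integers congruent modulo $D$ to those of $u_j$.

Let $K_j^+$ be the identity component of $(K_j\otimes\R)^\times$. The points $(u_j\gamma_j)$, with $\gamma_j\in K_j^+$ of equal norms, fill a neighbourhood of $u$ in $V(\R)$, and also its multiples by positive scalars. Fix such a point $y=(u_j\gamma_j)$ with all coordinates $y_{j,i}$ in $(0,1)$. Fix a small $\delta>0$ and put $I_{j,i}=[(y_{j,i}-\delta)X,(y_{j,i}+\delta)X]$. We will show that for large $X$ there is a prime solution $\vx\equiv\vb\md D$ in $\prod I_{j,i}$.

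This is enough. Suppose that a polynomial vanishes at all these solutions but not on the cone $V$. Among its homogeneous parts which do not vanish on $V$, the one of highest degree must vanish at every such $y$. These $y$ fill an open set of smooth real points, so they are Zariski dense, a contradiction.

We use the following bound repeatedly. In a fixed order of a product of number fields, the number of elements of norm $\pm a\ne0$ with all conjugates at most $X^2$ is
\begin{equation}\label{eq:divisor}
\ll\tau(a)^{O(1)}L^{O(1)}.
\end{equation}
Indeed, the maximal order has $\tau(a)^{O(1)}$ ideals of norm $a$. The conjugates of such an element are at least $X^{-O(1)}$, so by the unit theorem each ideal has $O(L^{O(1)})$ such generators.

\emph{Step 2: averaging.} Take $\nu,B$ from Lemma \ref{lem:model} with $s=2n-1$. By Chebotarev's theorem we can choose $k$ primes $p\le L^2$, prime to $D$ and to every $N(u_j)$, which split completely in the ray class field of each $K_j$ modulo $D_1$ and the real places. Let $d$ be their product. For each such $p$ choose two distinct primes of $K_j$ above $p$. They have totally positive generators congruent to $1$ modulo $D_1$, and after multiplying by units we may assume that all conjugates of these generators are $\asymp p^{1/n}$.

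Let $\Pi_j$ consist of the $2^k$ products obtained by choosing one of the two generators for each $p$. Each $\pi\in\Pi_j$ has norm $d$, and the conjugates of $\pi^{\pm1}$ are moderate. Put
\[A_{j,f}(\alpha)=2^{-k}\sum_{\pi\in\Pi_j}\prod_{i=1}^n(f1_{I_{j,i}})\big(\Tr(\omega^*_{j,i}u_j\pi\alpha)\big),\qquad T(f)=\sum_{(\alpha_j)}\prod_{j=1}^rA_{j,f}(\alpha_j),\]
where the last sum is over $\alpha_j\in\cO_j$ with $\alpha_j\equiv1\md{D_1}$ and $N(\alpha_1)=\dots=N(\alpha_r)$. A nonzero term of $T(\vartheta)$ gives a prime solution $(u_j\pi_j\alpha_j)$ of the required kind.

For each $j$, the linear forms in $A_{j,f}$ are pairwise non-proportional. This is clear for a single $\pi$. If $\pi\ne\pi'$, then $\omega^*_{j,i}\pi/(\omega^*_{j,i'}\pi')$ has valuations $1$ and $-1$ at two primes above some $p\mid d$, so it is irrational. The lattice $\pi\cO_j$ has index $d$ and contains $d\cO_j$, so Proposition \ref{prop:var} applies with $\cW=\cO_j$ and $Z\ll X^n/d$. Thus $\Delta_j=A_{j,\vartheta}-A_{j,\nu}$ satisfies
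\[\sum_{\alpha\in\cO_j}|\Delta_j(\alpha)|^2\ll2^{-k}L^{2n}X^n/d.\]
On the support of $A_{j,f}$ we have $0<|N(\alpha)|\ll X^n/d$, and all conjugates of $\alpha$ are at most $X^2$. Telescoping, and then using \eqref{eq:divisor} and Cauchy--Schwarz, we get
\begin{equation}\label{eq:Nerr}
T(\vartheta)-T(\nu)\ll L^{O(1)}\sum_j\sum_\alpha|\Delta_j(\alpha)|\,\tau(|N(\alpha)|)^{O(1)}\ll2^{-k/2}L^{O(1)}X^n/d.
\end{equation}

\emph{Step 3: the main term.} Fix $\pi_j\in\Pi_j$. The ring $\cE=\cO_1\otimes\dots\otimes\cO_r$ is free of rank $\lambda=n^{r-1}$ over each $\cO_j$. The relative norm $N_j:\cE\to\cO_j$ is a homogeneous polynomial map of degree $\lambda$, and $N(N_j(\xi))=N_{\cE/\Z}(\xi)$ is independent of $j$. We will take $\alpha_j=N_j(\xi)$.

The elements $\beta_j=X\gamma_j/\pi_j\in K_j^+$ have a common norm $\Theta\asymp X^n/d$. Choose $\lambda$th roots $\beta_j'\in K_j^+$ and put
\[\xi_0=\Theta^{-(r-1)/(n\lambda)}\beta_1'\otimes\dots\otimes\beta_r'\in\cE\otimes\R.\]
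Since $N_j(\beta_1'\otimes\dots\otimes\beta_r')=\beta_j\Theta^{(r-1)/n}$, we have $N_j(\xi_0)=\beta_j$ for all $j$. Let $\Omega=\xi_0U$, where $U$ is a fixed box around $1$ which is small in terms of $\delta$. For $\xi\in\Omega$, the coordinates of $u_j\pi_jN_j(\xi)=Xu_j\gamma_jN_j(\xi/\xi_0)$ lie in the intervals $I_{j,i}$.

The convex set $\Omega$ has volume $\asymp X^n/d$ and diameter at most $X^{1/\lambda+o(1)}$. So each class of $\cE$ modulo $h$ contains
\begin{equation}\label{eq:lattice}
h^{-n^r}\operatorname{vol}(\Omega)+O(X^{n-1/\lambda+o(1)})
\end{equation}
points of $\Omega$.

Restrict to $\xi\equiv1\md{D_1}$. Then $N_j(\xi)\equiv1\md{D_1}$, so the coordinates are integers prime to $D$. For $p<Q$ with $p\nmid D$, let $E_p$ be the set of $\xi$ for which $p$ divides
\[G(\xi)=\prod_{j,i}\Tr\big(\omega^*_{j,i}u_j\pi_jN_j(\xi)\big).\]
This is a polynomial of degree $rn^r$ with $p$-integral coefficients. We claim that it is nonzero modulo $p$.

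First, $u_j\pi_j\not\equiv0\md p$. If $p\nmid d$, then $\pi_j$ is a unit at $p$ and $u_j\not\equiv0\md p$ by primitivity. If $p\mid d$, then $u_j$ is a unit at $p$ and $\pi_j$ lies in just one of the $n\ge2$ primes above $p$. Hence $\alpha\mapsto\Tr(\omega^*_{j,i}u_j\pi_j\alpha)$ is a nonzero linear form modulo $p$. Next, $N_j$ is surjective over $\overline{\F}_p$, since it restricts to the $\lambda$th power map on $\cO_j\otimes\overline{\F}_p\cong\overline{\F}_p^{\,n}$. This proves the claim.

The proportion $g(p)$ of classes modulo $p$ which lie in $E_p$ is therefore at most $rn^r/p\le1/2$. By \eqref{eq:lattice} and Lemma \ref{lem:sieve}, there are $\gg L^{-O(1)}X^n/d$ points $\xi$ for which all the coordinates are rough.

Two points giving the same tuple $(N_j(\xi))$ have the same norm. By \eqref{eq:divisor}, there are $O(L^{O(1)}X^n/d)$ such pairs in $\Omega$. By Cauchy--Schwarz we obtain $\gg L^{-O(1)}X^n/d$ distinct tuples $(\alpha_j)$. Averaging over the $\pi_j$ gives $T(\nu)\ge e^{-O(B)}X^n/d$, and then \eqref{eq:Nerr} shows that $T(\vartheta)>0$ once $C_0$ is large.
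\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm:norm} with $D=M$ and $\vb=(1,\dots,1)$.
\end{proof}

\section{Examples}\label{sec:ex}
\begin{ex}
The norm forms of $\Q(\sqrt[3]2)$ and $\Q(\sqrt[3]3)$ in their power bases take the values $1$ and $4$ at $(1,1,1)$. By Corollary \ref{cor}, the cubic equation
\[4(p_1^3+2p_2^3+4p_3^3-6p_1p_2p_3)=p_4^3+3p_5^3+9p_6^3-9p_4p_5p_6\]
has a Zariski dense set of prime solutions. In particular it has infinitely many solutions in six distinct primes.
\end{ex}

\begin{ex}
The two sides of \eqref{eq:example} are norm forms for $\Q(\sqrt{-2})$ and $\Q(\sqrt{-1})$, and there are clearly positive real solutions. In $\Z_2$ take $x_1=x_2=x_4=1$ and $x_3^2=-71$. In $\Z_3$ take $x_2=x_3=x_4=1$ and $x_1^2=73$. For $p\ge5$, the Cauchy--Davenport theorem gives a solution in $\F_p^\times$, which lifts by Hensel's lemma.

So for every $D$ divisible by $8$ there is a class $\vb$ modulo $D$, with $b_1\equiv1\md8$ and entries prime to $D$, which is everywhere locally soluble in units. As we saw in the introduction, every prime solution in this class has $x_2=x_3$. The condition in Theorem \ref{thm:norm} therefore cannot be replaced by local solubility.
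\end{ex}

\end{document}
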